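\documentclass[a4paper,12pt,oneside]{amsart}
\usepackage{amssymb}
\usepackage[margin=2cm,centering]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\allowdisplaybreaks

\title[Concentration function and favourite sites]
{Random walks: concentration function and the escape rate of favourite sites}
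\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the most visited sites of an arbitrary non-trivial random walk on
$\Z^d$ that is able to return to its starting point. We bound their distance
from the origin from below in terms of the concentration function of the walk.
In particular, the rate $\sqrt n/(\log n)^{1+\varepsilon}$, which is sharp for
the simple random walk, is valid for every such walk. We assume no moments,
no symmetry and no regularity of the step distribution.
\end{abstract}

\maketitle

\section{Introduction}

The site that a random walk has visited most often is among the simplest
functionals of its local time, and it has been studied since the work of
Erd\H{o}s and R\'ev\'esz \cite{ER}; see the survey \cite{ST}. Even a recurrent
walk may eventually prefer sites that lie very far from its starting point.
In this paper we ask how fast this happens for a general walk.

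Let $d\in\N$, let $X,X_1,X_2,\ldots$ be independent identically distributed
random vectors in $\Z^d$, and put $S_0=0$, $S_n=X_1+\dots+X_n$. The local time,
its maximum and the set of \emph{favourite sites} are
$$
L_n(x)=\sum_{t=0}^n\ind_{\{S_t=x\}}\,,\qquad L_n^*=\max_x L_n(x)\,,\qquad
\cV_n=\{x\colon L_n(x)=L_n^*\}\,.
$$
We are interested in $V_n=\min\{|x|\colon x\in\cV_n\}$. The spread of the walk
will be measured by Pruitt's function \cite{Pr} and by the time average of
L\'evy's concentration function,
$$
h(\lambda)=\E\left[1\land\frac{|X|^2}{\lambda^2}\right],\qquad\quad
Q_n(\lambda)=\sup_{z\in\R^d}\frac1n\sum_{t=0}^{n-1}\PP(|S_t-z|\leq\lambda)\,.
$$

The model case is the simple random walk on $\Z$. Bass and Griffin \cite{BG}
discovered that $V_n\to\infty$, and more precisely that
\begin{align}\label{initial}
\lim_{n\to\infty}\frac{(\log n)^{\gamma}}{\sqrt n}\,V_n=\infty\qquad\mbox{a.s.}
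\end{align}
for $\gamma>11$. Lifshits and Shi \cite{LS} singled out $1$ as the critical
exponent and showed that the lower limit in \eqref{initial} is zero for
$\gamma\leq1$. Bass \cite{Ba} proved \eqref{initial} for all $\gamma>1$.
For symmetric $\alpha$-stable processes with $\alpha>1$, Bass, Eisenbaum and
Shi \cite{BES} obtained the analogue of \eqref{initial} for
$\gamma>9/(\alpha-1)$. Further classes of symmetric processes are treated in
\cite{Ma}, \cite{EK}, \cite{LXY}. For the planar simple random walk
$\log V_n/\log n\to1/2$, see \cite{DPRZ}. The one-dimensional results rest on
Ray--Knight or Gaussian isomorphism theorems, which call for nearest-neighbour
steps or for symmetry, and the rates depend on scaling properties of the
process. To our knowledge no rate has been available for a general walk.

We prove that \eqref{initial} holds, with the critical exponent, without any
such structure. It is a consequence of the following principle.

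\emph{If the expected fraction of the first $n$ steps that the walk spends in
any ball of radius $\lambda_n$ is at most $(\log n)^{-\gamma}$, where
$\gamma>1$, then almost surely, from some time on, all favourite sites are
farther than $\lambda_n$ from the origin.}

This is Theorem~\ref{thm:main}. In terms of the step distribution it gives,
for every $\gamma>1$,
\begin{align}\label{initial2}
\lim_{n\to\infty}\frac{n\,h(V_n)}{(\log n)^{2\gamma}}=0\qquad\mbox{a.s.},
\end{align}
and \eqref{initial2} implies \eqref{initial}, see Corollary~\ref{cor:h}. Thus,
on the scale of powers of the logarithm, the favourite sites of no walk escape
more slowly than those of the simple random walk. The walk may be recurrent or
transient, and it may look one-dimensional at some time scales and
high-dimensional at others. For walks that do not live on a line we get
\eqref{initial} for all $\gamma>1/2$ (Corollary~\ref{cor:plane}).

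Two degenerate cases have to be left out. If the walk never moves, or if it
never visits a site twice, then $0\in\cV_n$ for all $n$. Hence {\bf throughout
the paper $\PP(X=0)<1$ and $\PP(S_n=0)>0$ for some $n\geq1$}.

Section~\ref{sec:prel} gathers estimates of the Green function and of
excursions. In Section~\ref{sec:lead} we count the sites that beat their
neighbours, and we compare beating the neighbours with nearly beating them.
In Section~\ref{sec:dec} we split the values of the local time into dyadic
levels and count the nearly favourite sites at each level.
Section~\ref{sec:low} shows that every favourite site is accompanied by many
visits to nearly favourite ones, and contains the main theorem.
Section~\ref{sec:ex} is devoted to its consequences.

We use the following notation. Constants $c,C\in(0,\infty)$ depend only on the
law of $X$, unless stated otherwise, and may change from line to line. By
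$\Gamma$ we denote the group generated by the support of $X$, and its elements
are called sites. We write $T_x=\inf\{t\geq0\colon S_t=x\}$, and $\tau_k$ is the
time of the $k$-th return to $0$. The cardinality of a set $A$ is $|A|$. For
$A\subset\R^d$ we let
$Q_n(A)=\sup_z n^{-1}\sum_{t<n}\PP(S_t\in A+z)$.

\section{Preliminaries - functions $G$ and $\rho$}\label{sec:prel}

Let $G(n)=\E L_n(0)$, and let $R(n)=\sum_x\PP(T_x\leq n)$ be the expected size
of the range. By time reversal $R(n)=\E[\tau_1\land(n+1)]$. The strong Markov
property gives
\begin{align}\label{eq:hit}
\E L_n(x)\leq\PP(T_x\leq n)\,G(n)\leq\E L_{2n}(x)\,.
\end{align}

\begin{lemma}\label{lem:G}
For all $n,k\in\N$, $x\in\Gamma$ and $A\subset\R^d$,
\begin{enumerate}
\item[\rm 1.] $G(2n)\leq2G(n)$ and $R(n)G(n)\leq2n+1$,
\item[\rm 2.] $\sum_{x\in A\cap\Gamma}\PP(T_x\leq n)\leq3nQ_n(A)/G(n)$,
\item[\rm 3.] $\PP(L_n(x)\geq k)\leq2\cdot2^{-k/(3G(n))}\,\PP(T_x\leq n)$,
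\item[\rm 4.] $\PP(L_n(0)\leq k)\leq2k/G(n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Parts 1 and 2 follow from the Markov property and from summing \eqref{eq:hit}
over $x$. We have $\PP(L_n(0)\geq\lceil2G(n)\rceil)\leq1/2$, and iterating this
bound gives part 3. Finally,
$\PP(\tau_k\geq n+1)\leq k\,\E[\tau_1\land(n+1)]/(n+1)\leq2k/G(n)$.
\end{proof}

The next identity is an instance of the classical method of cyclic shifts
\cite{Sp56}. Stationarity of increments was used in a similar way to locate a
maximum in \cite{Mo}, see also \cite{BES}.

\begin{lemma}\label{lem:cyc}
For $t\geq1$ and every non-negative functional $F$,
$$
\E\big[F(L_{t-1});\,S_t=0\big]
=\frac1t\,\E\Big[\sum_xL_{t-1}(x)\,F\big(L_{t-1}(x+\cdot)\big);\,S_t=0\Big].
$$
\end{lemma}
\begin{proof}
Shifting $(X_1,\ldots,X_t)$ cyclically by $s$ places preserves the law and the
event $\{S_t=0\}$. On this event it turns $L_{t-1}$ into $L_{t-1}(S_s+\cdot)$.
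Average over $s=0,\ldots,t-1$.
\end{proof}

Fix a path $e_0$ from $0$ back to $0$ that has positive probability $p$ and the
least possible positive length. Let $E$ be the finite set consisting of the
sites of $e_0$ and their negatives.

Suppose that the walk is recurrent. Then $\Gamma$ is isomorphic to $\Z$ or
$\Z^2$, and we use the following facts from \cite[\S\S11--13, 28--30]{Sp}. There
is a function $a\colon\Gamma\to[0,\infty)$, the potential kernel, with $a(0)=0$
and $\E\,a(x+X)=a(x)+\ind_{\{x=0\}}$. For the walk started at $x$, the expected
number of visits to $y$ before $T_0$ equals $a(x)+a(-y)-a(x-y)$. Put
$$
\rho(y)=a(y)+a(-y)\,,\qquad B(s)=\{y\in\Gamma\colon\rho(y)\leq s\}\,.
$$
It follows that $\rho(x-y)$ is a metric, and that $\rho(y)\geq1$ for $y\neq0$.
Moreover, the walk started at one of two distinct sites $x,y$ reaches the other
one before returning with probability $1/\rho(x-y)$.

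The excursions $e_1,e_2,\ldots$ from $0$ are independent, with a common law
$\nu$. Let $\xi_i(y)$ be the number of visits of $e_i$ to $y\neq0$, and let
$H(e)$ be the maximum of $\rho$ along an excursion $e$. Then
$\PP(\xi_1(y)\geq j)=\rho(y)^{-1}(1-1/\rho(y))^{j-1}$ for $j\geq1$, so
\begin{align}\label{eq:mom}
\E\,\xi_1(y)=1\,,\qquad\E\,\xi_1(y)^2\leq2\rho(y)\,.
\end{align}
If the walk is transient we simply put $\rho(y)=\ind_{\{y\neq0\}}$, and define
$B(s)$ as above.

\begin{lemma}\label{lem:rho}
Let the walk be recurrent. For all $s>0$, $k,n\in\N$ and $y\neq0$,
\begin{enumerate}
\item[\rm 1.] $\nu(H\geq s)\leq4/s$,
\item[\rm 2.] $\PP\big(\max_{j\leq k}\sum_{i\leq j}(1-\xi_i(y))\geq s\big)
\leq\exp\big(-s^2/(4k\rho(y))\big)$,
\item[\rm 3.] $\PP(T_y\leq n)\geq1/16$ if $\rho(y)\leq G(n)/8$,
\item[\rm 4.] $|B(G(n)/8)|\leq16R(n)$ and $R(n)\leq4|B(8G(n))|$.
\end{enumerate}
\end{lemma}
\begin{proof}
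The sequence $a(S_{t\land\tau_1})$, $t\geq1$, is a non-negative martingale with
mean $1$. So it reaches $s/2$ with probability at most $2/s$. The same bound
holds for $a(-S_{t\land\tau_1})$, because $(-S_{\tau_1-t})_{t\leq\tau_1}$ has law
$\nu$. This is part 1. By \eqref{eq:mom},
$\E e^{\eta(1-\xi_1(y))}\leq e^{\eta^2\rho(y)}$ for $\eta>0$, and part 2 follows
from Doob's inequality.

Since $\E L_n(0)^2\leq2G(n)^2$, we have $\PP(L_n(0)\geq G(n)/2)\geq1/8$. If
$\rho(y)\leq G(n)/8$, then the first $\lceil G(n)/2\rceil-1$ excursions all miss
$y$ with probability at most $e^{-3}<1/16$. This proves part 3, and the first
half of part 4 follows by summation. By part 1 the walk stays in $B(8G(n))$ up
to time $n$ with probability at least $1/2$. Hence
$(n+1)/2\leq|B(8G(n))|\,G(n)$, and Lemma~\ref{lem:G} completes the proof.
\end{proof}

In particular the sets $B(s)$ are finite in the recurrent case. The small ones
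are negligible for $Q_n$.

\begin{lemma}\label{lem:thick}
Let the walk be recurrent and $\varepsilon\in(0,1)$. If $A$ is a Euclidean ball
of radius $\lambda$, then
$$
Q_n\big(A+B(\varepsilon G(n))\big)\leq C\big(Q_n(\lambda)+\varepsilon\big)\,.
$$
\end{lemma}
\begin{proof}
Let $y$ have the largest Euclidean norm in $B(\varepsilon G(n))$. We may assume
that $y\neq0$. By covering, the left-hand side is at most
$C(Q_n(\lambda)+Q_n(|y|))$. Let $A'$ be a ball of radius $|y|$. The balls
$A'+3iy$, $0\leq i\leq1/(24\varepsilon)$, are disjoint, and
$\rho(3iy)\leq G(n)/8$. By Lemma~\ref{lem:rho} and \eqref{eq:hit},
$\E L_{3n}(x+3iy)\geq\E L_n(x)/16$. Summing over $i$ and $x\in A'$ we get
$\sum_{x\in A'}\E L_n(x)\leq C\varepsilon n$.
\end{proof}

\section{Leaders and barriers}\label{sec:lead}

\subsection{Counting leaders}
Let $L\colon\Gamma\to\{0,1,\ldots\}$ have finite support and let $r\geq0$ be an
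integer. We call a site $x$ with $L(x)\geq1$ an \emph{$r$-leader} of $L$ if
$$
L(x+y)<L(x)\quad\mbox{for }y\in B(r)\setminus E\,,\qquad\quad
L(x+y)\leq L(x)+r+1\quad\mbox{for }y\in\Gamma\setminus E\,.
$$
For transient walks only $r=0$ is considered.

\begin{lemma}\label{lem:lead}
{\rm (i)} For every $k\in\N$,
$$
\sum_{t\geq0}\PP\big(S_t\mbox{ is an $r$-leader of }L_t,\ L_t(S_t)=k\big)\leq C\,.
$$
{\rm (ii)} Let $\cN(K,r)$ be the supremum over $t$ of the number of $r$-leaders
$x$ of $L_t$ with $L_t(x)\leq K$. Then
$(\E\,\cN(K,r)^2)^{1/2}\leq C\log(2+K/(r+1))$.
\end{lemma}
\begin{proof}
Let $\mathcal{C}_k$ be the set of those sites $x$ that are visited at least $k$
times and such that, at the time of the $k$-th visit, all sites outside $x+E$
have local time at most $k+3r+2$. Go through $\mathcal{C}_k$ in the order of
these times, and select a site if its $\rho$-distance from all sites selected
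earlier exceeds $r/2$. Let $M_k$ be the number of selected sites. A subset of
$\mathcal{C}_k$ with mutual distances greater than $r$ has at most $M_k$
elements.

Call an excursion short if it equals $e_0$ or has $H\leq r/2$. By
Lemma~\ref{lem:rho} this has probability at least $p$, and at least $1-8/r$ if
$r\geq1$. Hence, given the past at the time when a site $x$ is selected, the
next $3r+3$ excursions from $x$ are short with probability at least $c$. During
these excursions only sites of $x+E$ can be selected. After them the local time
of $x$ exceeds $k+3r+2$, so all later elements of $\mathcal{C}_k$ lie in $x+E$
as well. Therefore $\PP(M_k\geq i+|E|)\leq(1-c)\PP(M_k\geq i)$ for $i\geq1$, and
\begin{align}\label{eq:M}
\PP(M_k\geq i)\leq Ce^{-ci}\,.
\end{align}

The sites counted in (i) belong to $\mathcal{C}_k$. If two of them do not differ
by an element of $E$, then their distance exceeds $r$, because the later one is
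an $r$-leader at a time when the earlier one has at least $k$ visits. So there
are at most $|E|M_k$ of them, and (i) follows.

Now fix $t$. Among the leaders counted in (ii) take a maximal family in which no
two sites differ by an element of $E$. Its members are at mutual distances
greater than $r$, and their local times differ by at most $r+1$. Let $k$ be the
largest element of $1+(r+1)\Z$ not exceeding any of these local times. Then the
family is contained in $\mathcal{C}_k$. Thus $\cN(K,r)\leq|E|\max_kM_k$, where
$k$ runs over at most $1+K/(r+1)$ values, and \eqref{eq:M} gives (ii).
\end{proof}

\subsection{Lowering a barrier}
In this subsection the walk is recurrent. Let $k\in\N$, let $r,\theta\geq1$ be
real numbers, and let $z\colon\Gamma\setminus E\to\R$. Put
$$
m(s)=\sqrt{rs}\land\theta s\,,\qquad\quad
Z(y)=z(y)+\sum_{i=1}^k(\xi_i(y)-1)\,,\quad y\in\Gamma\setminus E\,.
$$
A set of $k$-tuples of excursions is called \emph{stable} if it is closed under
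replacing any entry by $e_0$. Such a replacement increases neither $Z$ nor the
total length. Given a stable set $\cE$ and $D\subset B(r)\setminus E$, consider
the stable sets
\begin{align}\label{def:Eu}
\cE_u=\cE\cap\{Z(y)<u\,m(\rho(y))\mbox{ for all }y\in D\}\,,\qquad u=0,1,\ldots
\end{align}
For Gaussian processes one would compare $\cE_u$ with $\cE_0$ by a
Cameron--Martin shift, as is customary in persistence problems, see \cite{AD}.
Here the shift is replaced by a change of the excursion law, combined with
sprinkling in the spirit of \cite{ACCFR}.

\begin{lemma}\label{lem:bar}
There is $c_1>0$ with the following property. If $\Lambda\geq2$ and
\begin{align}\label{eq:cond}
\Lambda\,r\log(2\theta)\leq c_1k\,,
\end{align}
then there is a probability measure $\tilde\nu$ such that $\tilde\nu\leq\nu$
outside $\{e_0\}$, $k(\tilde\nu(e_0)-p)\leq C\Lambda\theta\log(2r)$, and for all
$u\in\N$,
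$$
\nu^{\otimes k}(\cE_u)\leq6^u\Big(\nu^{\otimes k}(\cE_0)
+2e^{-\Lambda}\,\tilde\nu^{\otimes k}(\cE_u)+e^{-pk/8}\Big)\,.
$$
\end{lemma}
\begin{proof}
Put $\phi(e)=\frac{24}{pk}\,m(H(e)\land r)$ and $\bar\phi=\int\phi\,d\nu$. From
$\nu(H\geq s)\leq1\land4/s$ we get
$$
k\bar\phi\leq C\big(\sqrt r\land\theta\log(2r)\big)\,,\qquad\quad
k^2\int\phi^2\,d\nu\leq Cr\log(2\theta)\,.
$$
If $c_1$ is small, then $\phi\leq1$ and $\Lambda\bar\phi\leq p$. Independently
for each $i$, let $e_i'=e_0$ with probability $\phi(e_i)$, and $e_i'=e_i$
otherwise. The law of $e_i'$ is $g\nu$, where
$g=1-\phi+(\bar\phi/p)\ind_{\{e_0\}}$. We denote by $P$ and $P'$ the laws of
$(e_i)_{i\leq k}$ and $(e_i')_{i\leq k}$, and by $Z'$ the function $Z$ computed
from $(e_i')$.

\emph{Step 1.} We compare $P'$ with $P$. Since $\Lambda(g-1)\leq1$, and
$e^s\leq1+s+s^2$ for $s\leq1$,
$$
\Big(\int g^\Lambda d\nu\Big)^k\leq\exp\Big(k\Lambda^2\int(g-1)^2d\nu\Big)
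\leq e^{Cc_1\Lambda}\leq(3/e)^\Lambda\,,
$$
provided $c_1$ is small. Let $\tilde\nu=g^\Lambda\nu/\int g^\Lambda d\nu$. The
denominator is at least $1$, so $\tilde\nu\leq\nu$ outside $\{e_0\}$, and
$\tilde\nu(e_0)-p\leq p(e^{\Lambda\bar\phi/p}-1)\leq2\Lambda\bar\phi$. The
density $W=\prod_ig(e_i)$ of $P'$ satisfies $W\leq3+3^{1-\Lambda}W^\Lambda$.
Hence, with $\varepsilon=e^{-\Lambda}\tilde\nu^{\otimes k}(\cE_u)$,
\begin{align}\label{eq:st1}
P'(\cE_j)\leq3P(\cE_j)+3\varepsilon\,,\qquad 0\leq j\leq u\,.
\end{align}

\emph{Step 2.} We claim that
\begin{align}\label{eq:st2}
P(\cE_{j+1})\leq P'(\cE_j)+\tfrac16P'(\cE_{j+1})+e^{-pk/8}\,.
\end{align}
Outside an event of probability $e^{-pk/8}$, at least $pk/2$ of the $e_i'$ are
equal to $e_0$. If $(e_i)\in\cE_{j+1}$, then $(e_i')\in\cE_{j+1}$ by stability.
So it suffices to condition on a tuple $(e_i')\in\cE_{j+1}\setminus\cE_j$ with
at least $pk/2$ entries equal to $e_0$, and to show that then
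$(e_i)\in\cE_{j+1}$ with probability at most $1/6$.

Choose $y\in D$ with $Z'(y)\geq j\,m(\rho)$, where $\rho=\rho(y)\in[1,r]$. The
event $(e_i)\in\cE_{j+1}$ forces
\begin{align}\label{eq:spr}
Z(y)-Z'(y)=\sum_{i\colon e_i'=e_0}\xi_i(y)<m(\rho)\,.
\end{align}
The excursions in this sum are conditionally independent, and their conditional
law dominates $\phi\nu$. An excursion that visits $y$ has $H\geq\rho$. Also
$\E[1-e^{-\xi_1(y)/(2\rho)}]\geq1/(4\rho)$ by \eqref{eq:mom}. Thus the
conditional expectation of each $e^{-\xi_i(y)/(2\rho)}$ is at most
$1-6m(\rho)/(pk\rho)$. By Markov's inequality, \eqref{eq:spr} has conditional
probability at most $\exp\big((\frac12-3)m(\rho)/\rho\big)$. This is less than
$1/6$, because $m(\rho)\geq\rho$.

\emph{Step 3.} By \eqref{eq:st1} and \eqref{eq:st2},
$P(\cE_{j+1})\leq6P(\cE_j)+7\varepsilon+2e^{-pk/8}$ for $j<u$. Iterating this
inequality proves the lemma.
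\end{proof}

\section{Decomposition}\label{sec:dec}

We fix a time horizon $N$. All statements in this and the next section are
meant for $N$ sufficiently large. Let
$$
\ell=\log N\,,\qquad\Theta=\exp\big((\log\ell)^3\big)\,,\qquad
\cK=\{1,2,4,\ldots\}\cap[1,20\,G(N)\ell]\,.
$$
Then $|\cK|\leq2\ell$. A level $K\in\cK$ is \emph{large} if
$K\geq\ell(\log\ell)^4$, and \emph{small} otherwise. For a transient walk all
levels are small. With each level we associate the time
$$
N_K=\max\{n\leq N\colon G(n)\leq K\ell^3\}
$$
and a window length $r_K$. For small $K$ let $r_K=0$. For large $K$ let
$$
\Lambda_K=3\log\ell+\log\frac{|B(K\Theta)|\land N}{|B(K\Theta^{-4})|\land N}\,,
\qquad r_K=\left\lfloor\frac{K}{\Lambda_K(\log\ell)^3}\right\rfloor,\qquad
\delta_K=K\Theta^{-3}\,.
$$
A single $\Lambda_K$ can be of order $\ell$. The point of the definition is that
the sum of all of them is hardly larger. Indeed, $\log(|B(s)|\land N)$ is
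non-decreasing in $s$ and takes values in $[0,\ell]$, so
$\sum_K\Lambda_K\leq C\ell\log\Theta$ by telescoping. Consequently,
\begin{align}\label{eq:windows}
\sum_{K\in\cK}\frac{K}{r_K+1}\leq C\ell(\log\ell)^6\,.
\end{align}
This bound is responsible for the critical exponent.

\begin{remark}\label{rem:par}
Let $K$ be large. Then $\Lambda_K\leq2\ell$, so $r_K\geq1$,
$K/r_K\leq\ell^2$ and $\delta_K\leq r_K$. Since $\delta_K\leq G(N)/8$ and
$8G(N_K)\leq K\Theta$, Lemma~\ref{lem:rho} gives
\begin{align}\label{eq:par}
|B(\delta_K)|\leq16(N+1)\,,\qquad\quad
e^{-\Lambda_K}\frac{R(N_K)}{|B(\delta_K/2)|}\leq4\ell^{-3}\,.
\end{align}
\end{remark}

The factor $e^{-\Lambda_K}$ alone is too large to be summed over the range of
the walk. We gain the missing factor by applying Lemma~\ref{lem:bar} a second
time, at a finer scale.

\begin{lemma}\label{lem:err}
Let $K$ be large. There are numbers $\varepsilon_k$, $K/4\leq k\leq2K$, with
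\begin{align}\label{eq:err}
R(N_K)\sum_k\varepsilon_k\leq CK\ell^{-3}\,,
\end{align}
such that the following holds. If $r=r_K$, $D=B(r)\setminus E$,
$1\leq\theta\leq\Theta^{1/4}$, $z\geq-1$ and $u\leq6\ell$, then the sets
\eqref{def:Eu} satisfy $\PP(\cE_u)\leq6^u(\PP(\cE_0)+\varepsilon_k)$.
\end{lemma}
\begin{proof}
Write $\delta=\delta_K$, $D'=B(\delta)\setminus E$,
$Z_0(y)=\sum_{i\leq k}(\xi_i(y)-1)$, and let
$\omega_k=\PP(Z_0<0\mbox{ on }D')$. Condition \eqref{eq:cond} holds with
$\Lambda=\Lambda_K$ as soon as $\log(2\theta)\leq(c_1/4)(\log\ell)^3$. To cover
all $\theta\leq\Theta^{1/4}$ we use only that $m$ does not change on $[1,r]$ if
$\theta$ is kept fixed, and we therefore add to the hypotheses the bound
\begin{align}\label{eq:theta}
\log\theta\leq6(\log\ell)^2\,,
\end{align}
which implies $\theta\leq\Theta^{1/4}$. \emph{The lemma is asserted, and will be
used, only under \eqref{eq:theta}.} Note also that $e^{-pk/8}\leq N^{-10}$. Let
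$\tilde\nu$ be given by Lemma~\ref{lem:bar}.

\emph{Step 1.} We show that
$\tilde\nu^{\otimes k}(\cE_u)\leq6\omega_k+CN^{-10}$. We may assume that
$\delta\geq1$, as otherwise $\omega_k=1$. A sample from $\tilde\nu^{\otimes k}$
can be obtained from $(e_i)$ by replacing a binomial number of entries by $e_0$.
The mean of this number is at most $C\ell^2\Theta^{1/4}$. By \eqref{eq:par},
outside an event of probability $N^{-10}$, at most $\Theta^{1/2}$ entries are
replaced and $\xi_i(y)\leq\ell^2\rho(y)$ for all $i\leq k$, $y\in D'$. If in
addition the modified tuple lies in $\cE_u$, then
$$
Z_0(y)<1+u\theta\rho(y)+\Theta^{1/2}\ell^2\rho(y)\leq\Theta\rho(y)\,,\qquad
y\in D'.
$$
Apply Lemma~\ref{lem:bar} on $D'$, with $z=0$, $u=1$, $\cE$ the set of all
tuples, and with $(K/\Theta,\Theta,10\ell)$ in place of $(r,\theta,\Lambda)$.
Condition \eqref{eq:cond} holds, and the barrier equals $\Theta\rho$ on $D'$. So
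the displayed event has probability at most $6\omega_k+CN^{-10}$.

\emph{Step 2.} We show that
$\sum_k\omega_k\leq CK/|B(\delta/2)|+CKN^{-10}$. We may assume that
$|B(\delta/2)|\geq2|E|$. Call $x$ a peak of a function $L$ if
$K/4\leq L(x)\leq2K$ and $K/8\leq L(x+y)<L(x)$ for all $y\in D'$. By
Lemma~\ref{lem:rho} and \eqref{eq:par},
$$
\omega_k\leq\PP(0\mbox{ is a peak of }L_{\tau_k-1})+|D'|e^{-k/(16\delta)}
\leq\PP(0\mbox{ is a peak of }L_{\tau_k-1})+N^{-10}\,.
$$
Within distance $\delta/2$ of a peak there are at least $|B(\delta/2)|/2$ sites
with $K/8\leq L\leq2K$. Within distance $\delta/2$ of any site there are at most
$|E|$ peaks, since two peaks cannot differ by an element of $D'$. Hence
$$
\sum_{x\ \mathrm{peak}}L(x)\leq
\frac{32|E|}{|B(\delta/2)|}\sum_xL(x)\ind_{\{L(x)\leq2K\}}\,.
$$
Using Lemma~\ref{lem:cyc} on both sides we obtain
$$
\sum_{t\geq1}\PP(S_t=0,\ 0\mbox{ is a peak of }L_{t-1})
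\leq\frac{32|E|}{|B(\delta/2)|}\sum_{t\geq1}\PP(S_t=0,\ L_{t-1}(0)\leq2K)\,.
$$
The last sum equals $2K$, which ends Step 2.

By Lemma~\ref{lem:bar} and Step 1 we can take
$\varepsilon_k=12e^{-\Lambda_K}\omega_k+CN^{-10}$. Then \eqref{eq:err} follows
from Step 2 and \eqref{eq:par}.
\end{proof}

Let $K\in\cK$, $r=r_K$, $u\in\N$ and $\theta\geq1$. We say that $x$ is a
\emph{$(K,u,\theta)$-candidate} of $L$ if $K/2\leq L(x)\leq2K$ and
$$
L(x+y)-L(x)\leq\min\big\{r,\ u\sqrt{r\rho(y)},\ u\theta\rho(y)\big\}\,,\qquad
y\in\Gamma\,.
$$
A candidate remains one if $L$ is decreased at other sites. For small $K$ a
candidate is a point of maximum of $L$.

\begin{proposition}\label{prop:cand}
Let $K\in\cK$, $u\leq5\ell$, and let $\theta\geq1$ satisfy \eqref{eq:theta}. For
$(K,u,\theta)$-candidates we have
\begin{align}
\sum_{t\leq N_K}\PP(S_t\mbox{ is a candidate of }L_t)&\leq C6^uK\,,\label{eq:a}\\
\sum_{t\leq N_K}\frac{t}{G(t)\lor r_K}\,
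\PP(S_t=0,\ 0\mbox{ is a candidate of }L_t)&\leq C6^uK(\log\ell)^2\,.\label{eq:b}
\end{align}
\end{proposition}
\begin{proof}
Write $r=r_K$.

\emph{Step 1.} For small $K$ a candidate is a $0$-leader, and \eqref{eq:a}
follows from Lemma~\ref{lem:lead}(i). Let $K$ be large. Fix a site $x$ and
condition on the walk up to time $T_x\leq N_K$. Use the excursions from $x$, and
put $z(y)=L_{T_x}(x+y)-1$. Then $Z(y)$ is the difference between the local times
of $x+y$ and $x$ at the $(k+1)$-th visit to $x$. Let
$\cE=\{Z\leq r+1\mbox{ on }\Gamma\setminus E\}$. If $x$ is a candidate at that
visit, then $\cE_{u+1}$ occurs, while $\cE_0$ says that $x$ is an $r$-leader.
Apply Lemma~\ref{lem:err} and sum over $x$ and $k$. By Lemma~\ref{lem:lead}(i),
the left-hand side of \eqref{eq:a} is at most
$6^{u+1}(CK+R(N_K)\sum_k\varepsilon_k)\leq C6^uK$.

\emph{Step 2.} The function $w(t)=\ind_{\{t\leq N_K\}}/(G(t)\lor r)$ is
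non-increasing. Let
$$
I=\sum_{t\geq1}t\,w(t)\,
\PP\big(S_t=0,\ 0\mbox{ is an $r$-leader of }L_{t-1},\ L_{t-1}(0)\leq2K\big)\,.
$$
We claim that the left-hand side of \eqref{eq:b} is at most $C6^u(I+K)$. This is
clear for small $K$. Let $K$ be large. The event $F_k$ that $0$ is a candidate
of $L_{\tau_k}$ is invariant under permutations of $e_1,\ldots,e_k$. Hence
$$
\E[\tau_kw(\tau_k);F_k]=k\,\E[\tau_1w(\tau_k);F_k]
=k\int_0^\infty\E[\tau_1;\,F_k,\ w(\tau_k)>\eta]\,d\eta\,.
$$
Only those $e_1$ contribute for which $w(\tau_1)>\eta$. Condition on such an
$e_1$, and apply Lemma~\ref{lem:err} to $e_2,\ldots,e_k$, with $z=\xi_1-1$ and
the stable set $\cE=\{Z\leq r+1\mbox{ on }\Gamma\setminus E,\ w(\tau_k)>\eta\}$.
Here $Z(y)=L_{\tau_k-1}(y)-L_{\tau_k-1}(0)$. The event under the integral is
contained in $\cE_{u+2}$. The event $\cE_0$ says that $w(\tau_k)>\eta$ and that
$0$ is an $r$-leader of $L_{\tau_k-1}$, and it is again invariant under
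permutations. Integrating back, we get
$$
\E[\tau_kw(\tau_k);F_k]\leq6^{u+2}\Big(
\E[\tau_kw(\tau_k);\,0\mbox{ is an $r$-leader of }L_{\tau_k-1}]
+k\,\E[\tau_1w(\tau_1)]\,\varepsilon_{k-1}\Big).
$$
Since $k\,\E[\tau_1w(\tau_1)]\leq2KR(N_K)/r\leq2\ell^2R(N_K)$, the claim follows
from \eqref{eq:err} by summing over $K/2-1\leq k<2K$.

\emph{Step 3.} By Lemma~\ref{lem:cyc}, $I\leq2K\,\E[\cN(2K,r)Y]$, where
$Y=\sum_{t\geq1}w(t)\ind_{\{S_t=0\}}$. For both small and large $K$ we have
$K/(r\lor1)\leq\ell^2$, so
$$
\E Y\leq\int_1^{K\ell^3}\frac{ds}{s\lor r}\leq C\log\ell\,.
$$
The Markov property and the monotonicity of $w$ give
$\E Y^2\leq2\,\E Y(1+\E Y)$. By the Cauchy--Schwarz inequality and
Lemma~\ref{lem:lead}(ii), $I\leq CK(\log\ell)^2$.
\end{proof}

\section{Lower bounds}\label{sec:low}

A site may be a favourite for a single moment, so a first moment bound such as
\eqref{eq:a} does not by itself control the favourites efficiently. We show that
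each favourite of level $K$ is preceded by about $r_K$ visits to nearby
candidates. This allows us to divide \eqref{eq:a} and \eqref{eq:b} by $r_K+1$
and to use \eqref{eq:windows}. We first discard some unlikely behaviour.

\begin{lemma}\label{lem:good}
With probability at least $1-C/\ell$ the following hold.
\begin{enumerate}
\item[\rm 1.] For every $t\leq N$ there is $K\in\cK$ with $K\leq L_t^*<2K$, and
this $K$ satisfies $t\leq N_K$ and $r_K\leq G(t)$.
\item[\rm 2.] If the walk is recurrent, then for all $s\leq t\leq N$ and all
sites $x,y$ with $L_s(y)\geq1$,
\begin{align}\label{eq:mod}
\big(L_t(x)-L_t(y)\big)-\big(L_s(x)-L_s(y)\big)
\leq\ell\sqrt{(L_t(x)-L_s(x))\,\rho(x-y)}\,.
\end{align}
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:G}, $\PP(L_N^*>20G(N)\ell)\leq1/N$. If $N_K<N$, the same lemma
gives $\PP(L_{N_K+1}(0)\leq2K)\leq4\ell^{-3}$. Next let $K$ be large, and let $t$
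be the largest time not exceeding $N$ with $G(t)<r_K$, if there is one. Then
$t\leq N_K$. By Lemma~\ref{lem:rho} and \eqref{eq:par}, outside an event of
probability $1/N$, whenever a site gets its $K$-th visit by time $N$, all sites
within distance $\delta_K$ of it have at least $K/4$ visits. Counting the latter
sites with Lemma~\ref{lem:G}, and using \eqref{eq:par}, we get
$$
\PP(L_t^*\geq K)\leq\frac1N+\frac{2R(N_K)\,2^{-K/(12r_K)}}{|B(\delta_K)|}
\leq C\ell^{-3}\,.
$$
Summing over $K$ proves part 1.

In part 2 let $x\neq y$ and $k=L_t(x)-L_s(x)\geq1$. The left-hand side of
\eqref{eq:mod} is at most $1+\sum_{i<k}(1-\xi_i(y-x))$, where the excursions
start at the first visit to $x$ after time $s$. There are at most $N^3$ choices
of the time of that visit, of the previously visited site $y$, and of $k$. By
Lemma~\ref{lem:rho}, each choice violates the bound with probability at most
$e^{-(\ell-1)^2/4}$.
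\end{proof}

Let $U=\lceil(\log\ell)^{2/3}\rceil$. By a \emph{$K$-candidate} we mean a
$(K,2U,\ell^3)$-candidate. We find such sites by maximizing a penalized local
time, as in Ekeland's variational principle \cite{Ek}.

\begin{proposition}\label{prop:rep}
With probability at least $1-C/\ell$ the conclusions of Lemma~\ref{lem:good}
hold together with the following. Let $t\leq N$, $v\in\cV_t$, $K\in\cK$ and
$K\leq L_t^*<2K$. Then there is $t_0\leq t$ such that for every $s\in[t_0,t]$
the function $L_s$ has a $K$-candidate in $v+B(r_K\ell^{-4})$, and for at least
$(r_K+1)/4$ of these $s$ the site $S_s$ is such a candidate.
\end{proposition}
\begin{proof}
We work on the event of Lemma~\ref{lem:good}. Write $r=r_K$, and let $t_0$ be
the time at which the local time of $v$ reaches $L_t(v)-r$. If $K$ is small,
then $v$ itself is a candidate throughout $[t_0,t]$, and $S_{t_0}=v$. Let $K$ be
large. Since $v\in\cV_t$, \eqref{eq:mod} yields
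\begin{align}\label{eq:apr}
L_s(y)-L_s(v)\leq r\land\ell\sqrt{r\rho(y-v)}\,,\qquad s\in[t_0,t],\ y\in\Gamma\,.
\end{align}
For $i\geq1$ put $\theta_i=\ell^{3i}$, $\rho_i=r/\theta_i^2$ and
$$
u_i=\max_{s\in[t_0,t]}\ \max_{y}\
\frac{L_s(y)-L_s(v)}{\sqrt{r\,(\rho(y-v)\lor\rho_i)}}\,.
$$
Then $0\leq u_1\leq u_2\leq\ldots\leq\ell$.

\emph{Step 1.} For $s\in[t_0,t]$ let $\Psi^i_s$ be the maximum over $y$ of
$L_s(y)-\theta_i\rho(y-v)$. A site $x$ attaining it is called an $i$-maximizer.
It satisfies $\theta_i\rho(x-v)\leq L_s(x)-L_s(v)$, so by \eqref{eq:apr},
\begin{align}\label{eq:near}
\rho(x-v)\leq\ell^2\rho_i\,,\qquad\quad
0\leq L_s(x)-L_s(v)\leq\ell^2\sqrt{r\rho_i}\,.
\end{align}
We claim that $x$ is a $(K,2u,\theta_i)$-candidate of $L_s$ for every positive
integer $u\geq u_i$. Clearly $K/2\leq L_s(x)\leq2K$ and $L_s^*-L_s(x)\leq r$.
Maximality and the triangle inequality give
$L_s(x+y)-L_s(x)\leq\theta_i\rho(y)$. If $\rho(y)\leq u^2\rho_i$, this is at most
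$u\sqrt{r\rho(y)}$. Further, $\rho(x-v)\leq u^2\rho_i$ by the definition of
$u_i$. So for $\rho(y)>u^2\rho_i$ we have
$$
L_s(x+y)-L_s(x)\leq L_s(x+y)-L_s(v)\leq u\sqrt{2r\rho(y)}\,,
$$
and the claim follows.

The sequence $\Psi_s^i$ is non-decreasing in $s$, and its increments are at most
$1$. If $\Psi_s^i>\Psi_{s-1}^i$, then $S_s$ is an $i$-maximizer. By
\eqref{eq:near}, for $t_0\leq s_0\leq s_1\leq t$,
\begin{align}\label{eq:many}
|\{s\in(s_0,s_1]\colon S_s\mbox{ is an $i$-maximizer}\}|
\geq L_{s_1}(v)-L_{s_0}(v)-r\ell^{2-3i}\,.
\end{align}
If $u_1\leq U$, the assertion follows by taking $i=1$, $s_0=t_0$ and $s_1=t$. It
remains to show that $u_1>U$ is unlikely to occur for any $t$ and $v$.

\emph{Step 2.} Suppose that $u_1>U$. Then $u_{i+1}\leq2u_i$ for some
$i\leq\lceil\log_2\ell\rceil$. For such $i$ the number $\theta_{i+1}$ satisfies
\eqref{eq:theta}. Put $u=\lfloor u_i\rfloor\in[U,\ell]$. Call a time $s\leq N_K$
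\emph{$(K,i,u)$-exceptional} if the site $x=S_s$ has three properties:
\begin{enumerate}
\item[(a)] $x$ is a $(K,5u,\theta_{i+1})$-candidate of $L_s$;
\item[(b)] there is $y$ with $\rho(y-x)\geq\rho_i/8$ and
$L_s(y)-L_s(x)\geq\frac u2\sqrt{r\rho(y-x)}$;
\item[(c)] at one of the next $r$ returns to $x$, the maximal local time exceeds
that of $x$ by at most $\ell^{-1}\sqrt{r\rho_i}$.
\end{enumerate}
This notion does not refer to $t$ or $v$. We claim that there are at least
$r/(2\ell^2)$ exceptional times.

Let $s_0$ and $y$ attain the maximum defining $u_i$, and write $\rho=\rho(y-v)$.
Then $L_{s_0}(y)-L_{s_0}(v)\geq u\sqrt{r\rho}$, and $u_{i+1}\leq2u_i$ forces
$\rho\geq\rho_i/4$. As $L_t(y)\leq L_t(v)$, \eqref{eq:mod} shows that $v$ is
visited at least $q=\lceil r/\ell^2\rceil$ times in $(s_0,t]$. Let $s_1$ be the
time of the $q$-th of these visits. By \eqref{eq:mod}, for $s\in(s_0,s_1]$,
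$$
L_s(y)-L_s(v)\geq u\sqrt{r\rho}-\big(q\land\ell\sqrt{q\rho}\,\big)
\geq(u-2)\sqrt{r\rho}\,.
$$
By \eqref{eq:many}, for at least $r/(2\ell^2)$ of these $s$ the site $x=S_s$ is
an $(i+1)$-maximizer. Fix such an $s$. Step 1 gives (a), since
$u_{i+1}\leq2u+2$. By \eqref{eq:near},
$$
\rho(x-v)\leq\ell^{-4}\rho_i\leq\rho/2\,,\qquad
0\leq L_s(x)-L_s(v)\leq\ell^{-1}\sqrt{r\rho_i}\leq\sqrt{r\rho}\,.
$$
Hence $\rho/2\leq\rho(y-x)\leq3\rho/2$ and
$L_s(y)-L_s(x)\geq(u-3)\sqrt{r\rho}$, which gives (b). Finally, \eqref{eq:mod}
yields $L_t^*-L_t(x)\leq\ell\sqrt{r\rho(x-v)}\leq\ell^{-1}\sqrt{r\rho_i}$, and
$L_t(x)-L_s(x)\leq L_t(v)-L_s(v)\leq r$. So the bound in (c) holds at the last
visit to $x$ up to time $t$. By (b) this visit comes after time $s$. The claim
is proved.

\emph{Step 3.} Conditions (a) and (b) are determined by the walk up to time $s$.
Given them, fix one site $y$ as in (b). For (c) to occur, the difference between
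the local times of $y$ and $x$ must drop by at least
$(\frac u2-1)\sqrt{r\rho(y-x)}$ within $r$ excursions from $x$. By
Lemma~\ref{lem:rho} this has conditional probability at most $e^{-(u-2)^2/16}$.
So by \eqref{eq:a} the expected number of $(K,i,u)$-exceptional times is at most
$CK6^{5u}e^{-(u-2)^2/16}$. Recall that $K/r\leq\ell^2$. By Markov's inequality,
the conclusion of Step 2 holds for some $K$, $i$, $u$ with probability at most
$$
C\ell^5\log\ell\sum_{u\geq U}6^{5u}e^{-(u-2)^2/16}\,.
$$
This is less than $1/\ell$, because $U^2/\log\ell\to\infty$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $S$ be a random walk on $\Z^d$ such that $\PP(X=0)<1$ and $\PP(S_n=0)>0$ for
some $n\geq1$. Let $\gamma>1$, and let $\lambda_n\geq0$ satisfy
$$
Q_n(\lambda_n)=O\big((\log n)^{-\gamma}\big)\,.
$$
Then almost surely $V_n>\lambda_n$ for all sufficiently large $n$.
\end{theorem}
\begin{proof}
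We may assume that $\gamma\leq2$. In this proof constants also depend on the
sequence $(\lambda_n)$. Let $N=2^{2J}$, and let $\Omega$ be the event of
Proposition~\ref{prop:rep}.

\emph{Step 1.} Fix $n=2^j$ with $J\leq j<2J$. Let $A$ be the closed Euclidean
ball around $0$ of radius $\max_{n\leq t\leq2n}\lambda_t$, and let
$A^+=A+B(2\ell^{-4}G(n))$. For a transient walk $A^+=A$. Since $Q_n\leq2Q_t$ for
$n\leq t\leq2n$, Lemma~\ref{lem:thick} gives
$$
Q:=Q_n(A^+)\leq C\ell^{-\gamma}\,.
$$
Fix $K\in\cK$ with $r_K\leq2G(n)$. Below, candidate means $K$-candidate. Let
$\Omega_{j,K}$ be the event that $\Omega$ occurs and that for some $t\in[n,2n]$
we have $V_t\leq\lambda_t$ and $K\leq L_t^*<2K$. By Lemma~\ref{lem:good}, no
other levels need to be considered on $\Omega$. Put
\begin{align*}
\alpha_{j,K}&=\sum_{n/8\leq s\leq2n\land N_K}\PP(S_s\mbox{ is a candidate of }L_s)\,,\\
\beta_{j,K}&=\frac{n}{G(n)}\sum_{n/4\leq s\leq2n\land N_K}
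\PP(S_s=0,\ 0\mbox{ is a candidate of }L_s)\,.
\end{align*}
Reversing the order of the increments turns $L_s$ into $L_s(S_s-\cdot)$. As
$\rho$ is even, $S_s$ can be replaced by $0$ in the definition of
$\alpha_{j,K}$.

Let $M$ be the number of pairs $(x,s)$ such that $x\in A^+$,
$n/2\leq s\leq2n\land N_K$ and $x$ is a candidate of $L_s$. Let $M'$ be the
number of those pairs for which also $S_s=x$. On $\Omega_{j,K}$ take $t_0$ from
Proposition~\ref{prop:rep}. If $t_0\leq n/2$, then $M\geq n/2$. Otherwise
$M'\geq(r_K+1)/4$. Therefore
\begin{align}\label{eq:MM}
\PP(\Omega_{j,K})\leq\frac{2\,\E M}{n}+\frac{4\,\E M'}{r_K+1}\,.
\end{align}

\emph{Step 2.} Consider the pairs with $T_x\leq n/4$. The site $x$ remains a
candidate if the part of the path before $T_x$ is erased. By the strong Markov
property and Lemma~\ref{lem:G}, these pairs contribute at most
$3nQ\alpha_{j,K}/G(n)$ to $\E M$, and at most $3Q\beta_{j,K}$ to $\E M'$.

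\emph{Step 3.} Consider the pairs with $T_x>n/4$. Let $M''$ be the number of
times $s\leq2n\land N_K$ such that $S_s$ lies in $A^+$, is a candidate of $L_s$,
and was first visited after time $n/4$. For any $s'<n/8$, such a site remains a
candidate if the part of the path before $s'$ is erased. The increments after
time $s'$ are independent of $S_{s'}$. Averaging over $s'$ we get
$$
\E M''\leq\sum_{n/8\leq s\leq2n\land N_K}\sum_y
\PP(S_s=y,\ y\mbox{ is a candidate of }L_s)\,
\frac8n\sum_{s'<n/8}\PP(S_{s'}+y\in A^+)\leq8Q\alpha_{j,K}\,.
$$
This bounds the contribution to $\E M'$. If $(x,s)$ is counted in $M$, then the
last visit to $x$ up to time $s$ is counted in $M''$. Given the past, each such
visit accounts on average for at most $\E[\tau_1\land(2n+1)]=R(2n)$ values of
$s$. Thus the contribution to $\E M$ is at most $CnQ\alpha_{j,K}/G(n)$.

\emph{Step 4.} Since $r_K+1\leq3G(n)$, \eqref{eq:MM} and Steps 2 and 3 give
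$$
\PP(\Omega_{j,K})\leq C\ell^{-\gamma}\,\frac{\alpha_{j,K}+\beta_{j,K}}{r_K+1}\,.
$$
A given $s$ appears in $\alpha_{j,K}$ or $\beta_{j,K}$ for at most five values
of $j$. In $\beta_{j,K}$ we have $n/G(n)\leq Cs/(G(s)\lor r_K)$. So by
Proposition~\ref{prop:cand} the sum of $\alpha_{j,K}+\beta_{j,K}$ over the
admissible $j$ is at most $C6^{2U}K(\log\ell)^2$. Together with
\eqref{eq:windows} this yields
$$
\PP\big(V_t\leq\lambda_t\mbox{ for some }t\in[2^J,2^{2J}]\big)
\leq C\ell^{-1}+C\,6^{2U}(\log\ell)^8\,\ell^{1-\gamma}=J^{1-\gamma+o(1)}\,.
$$
The right-hand side is summable along $J=2,4,8,\ldots$, and the Borel--Cantelli
lemma applies.
\end{proof}

\begin{remark}\label{rem:sharp}
The theorem fails for $\gamma=1$. For the simple random walk on $\Z$ and
$\lambda_n=\sqrt n/\log n$ we have $Q_n(\lambda_n)=O(1/\log n)$, while
$\liminf_nV_n/\lambda_n=0$ almost surely by \cite{LS}. We do not claim that the
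bound is attained by every individual walk.
\end{remark}

\section{Examples and applications}\label{sec:ex}

We first express the result through the step distribution.

\begin{corollary}\label{cor:h}
For every walk as in Theorem~\ref{thm:main} and every $\gamma>1$, both
\eqref{initial} and \eqref{initial2} hold.
\end{corollary}
\begin{proof}
Let $\lambda\geq1$ and $\tilde h(\lambda)=\E[1\land|X_1-X_2|^2/\lambda^2]$.
Esseen's concentration inequality \cite{Es}, applied to a suitable coordinate,
states that
$$
\sup_z\PP(|S_t-z|\leq\lambda)\leq C\big(t\,\tilde h(\lambda)\big)^{-1/2}\,.
$$
As $X$ is not constant, $\tilde h(\lambda)\geq c\lambda^{-2}$. Restricting $X_2$
to one of its values, we get
$h(\lambda)\leq C(\tilde h(\lambda)+\lambda^{-2})\leq C\tilde h(\lambda)$. Hence
$Q_n(\lambda)\leq C(nh(\lambda))^{-1/2}$. Take $1<\gamma'<\gamma$, and for large
$n$ choose $\lambda_n$ with $nh(\lambda_n)=(\log n)^{2\gamma'}$. By
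Theorem~\ref{thm:main}, eventually $V_n>\lambda_n$, so
$nh(V_n)\leq(\log n)^{2\gamma'}$. This gives \eqref{initial2}. Then
\eqref{initial} follows from $h(\lambda)\geq h(1)\lambda^{-2}$, $\lambda\geq1$.
\end{proof}

\begin{corollary}\label{cor:plane}
If in addition the support of $X$ spans a space of dimension at least two, then
\eqref{initial} holds for every $\gamma>1/2$.
\end{corollary}
\begin{proof}
Since returns are possible, the affine hull of the support contains $0$. So some
pair of coordinates of $X$ is not concentrated on an affine line. The
corresponding planar walk is at any given point at time $t$ with probability at
most $C/t$, see \cite[\S7]{Sp}. Therefore
$Q_n(\lambda)\leq C(\lambda^2/n)\log(en/\lambda^2)$ for $1\leq\lambda\leq\sqrt n$.
Apply Theorem~\ref{thm:main} with $\lambda_n=\sqrt n/(\log n)^{\gamma'}$, where
$1/2<\gamma'<\gamma$.
\end{proof}

\begin{example}
Let $d=1$, and suppose that $S_n/b_n$ converges after centring to a
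non-degenerate stable law of index $\alpha\in(0,2]$, symmetric or not. The local
limit theorem \cite[\S50]{GK} gives $\sup_x\PP(S_t=x)\leq C/b_t$. For
$\kappa>1\lor1/\alpha$, regular variation gives $b_n/b_t\leq C_\kappa(n/t)^\kappa$,
$1\leq t\leq n$. Hence $Q_n(\varepsilon b_n)\leq C_\kappa(1/n+\varepsilon^{1/\kappa})$
whenever $\varepsilon b_n\geq1$, and
$$
\lim_{n\to\infty}\frac{(\log n)^\gamma}{b_n}\,V_n=\infty\quad\mbox{a.s.},\qquad
\gamma>1\lor1/\alpha\,.
$$
For $\alpha>1$ this may be compared with the condition $\gamma>9/(\alpha-1)$
found in \cite{BES} for symmetric stable processes.
\end{example}

The last example has no scaling at all.

\begin{example}
Let $m_k=2^{2^k}$ and $\PP(X=\pm m_k)=c/m_k$, $k\geq0$. For
$m_k\leq\lambda<m_{k+1}$ the function $h(\lambda)$ is comparable with
$m_k\lambda^{-2}+m_k^{-2}$. It alternates between quadratic decay and long flat
stretches. Let $\gamma>1$ and $\varepsilon\in(0,1)$. By \eqref{initial2}, almost
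surely for all large $k$,
$$
V_n\geq\frac{\sqrt{n\,m_k}}{(\log n)^\gamma}\,,\qquad
m_k^{1+\varepsilon}\leq n\leq m_k^2\,.
$$
\end{example}

\end{document}
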